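\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Square functions and decoupling without loss]{Past the diagonal regime:\\ square functions and decoupling without loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a non-degenerate curve in $\R^n$ and even $p\le 2n$, Gressman, Guo, Pierce, Roos, and Yung proved an $L^p$ square function estimate, and hence a decoupling inequality, with a constant independent of the scale. We extend the square function estimate to all real $2\le p\le 2n$ and, when $n\ge6$, to $p=2n+2$, where off-diagonal solutions are present. We extend the decoupling inequality to the whole subcritical range $2\le p<n(n+1)$. This removes the $\ep$ from the subcritical Vinogradov mean value theorem, and the proof yields the diameter-free form of that theorem in every degree.
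\end{abstract}

\maketitle

\section{Introduction}

For a finite set $\mathcal S\subset\R$, let $J_{s,n}(\mathcal S)$ count the solutions in $\mathcal S^{2s}$ of the Vinogradov system
\[
x_1^j+\dots+x_s^j=x_{s+1}^j+\dots+x_{2s}^j\qquad(1\le j\le n).
\]
If $s\le n$, every solution is diagonal. Gressman, Guo, Pierce, Roos, and Yung \cite{GGPRY} turned a stable form of this fact into an $L^{2s}$ square function estimate whose constant does not depend on the scale $R$. The decoupling theorem of Bourgain, Demeter, and Guth \cite{BDG} and the square function theorem of Guth and Maldague \cite{GM} reach much larger exponents, but both lose a factor $R^\ep$. In this paper we prove estimates with no loss outside the diagonal regime.

\subsection{Square function estimates without loss}

Let $n\ge2$. A $C^n$ curve $\ga:[0,1]\to\R^n$ is non-degenerate if $\det(\ga',\dots,\ga^{(n)})$ never vanishes. For an interval $I$ and a ball $B=B(x_0,r)$ put
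\[
E_If(x)=\int_Ie^{2\pi ix\cdot\ga(t)}f(t)\,dt,\qquad w_B(x)=(1+|x-x_0|/r)^{-E},
\]
with $E>n$ fixed. Sums over $|I|=R^{-1}$ run over the dissection of $[0,1]$ into $R$ equal intervals.

\begin{thm}\label{thm:sq}
Let $\ga$ be a non-degenerate $C^n$ curve, and suppose that
\[
\text{\rm(a)}\quad 2\le p\le 2n,\qquad\text{or}\qquad\text{\rm(b)}\quad p=2n+2\ \text{ and }\ n\ge6.
\]
There is $C=C(\ga,n,p)$ such that for all $R$, all balls $B$ of radius at least $R^n$, and all $f\in L^1[0,1]$,
\begin{equation}\label{eq:sq}
\|E_{[0,1]}f\|_{L^p(w_B)}\le C\Big\|\Big(\sum_{|I|=R^{-1}}|E_If|^2\Big)^{1/2}\Big\|_{L^p(w_B)}.
\end{equation}
\end{thm}

The main theorem of \cite{GGPRY} is the case $p\in\{2,4,\dots,2n\}$. With $C_\ep R^\ep$ in place of $C$, the estimate holds in the sharp range $2\le p\le p_*:=n(n+1)/2+1$, by \cite{Mal,GM}. For $n=2$, part (a) in the form \eqref{eq:goal} below answers the planar case of a question of Carbery recorded in \cite{ADHPR}. Part (b) treats the exponent singled out in \cite[\S2]{GGPRY} as the first one obstructed by off-diagonal solutions. It shows that $2n$ is not in general the last exponent at which \eqref{eq:sq} holds. Some restriction on $n$ is needed, since $2n+2>p_*$ when $n\le3$. The loss also cannot be removed at $p_*$.

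\begin{prop}\label{prop:end}
For $n\ge3$ and $\ga(t)=(t,\dots,t^n)$, the best constant in \eqref{eq:sq} at $p=p_*$ tends to infinity with $R$.
\end{prop}

It is natural to conjecture that \eqref{eq:sq} holds for all $2\le p<p_*$. We do not prove this: apart from (b), the range $2n<p<p_*$ remains open.

\subsection{Decoupling without loss, and counting}

By Minkowski's inequality, \eqref{eq:sq} implies a decoupling inequality. For this consequence we reach every subcritical exponent.

\begin{thm}\label{thm:dec}
Let $\ga$ be a non-degenerate $C^n$ curve and $2\le p<n(n+1)$. There is $C=C(\ga,n,p)$ such that, for $R,B,f$ as above,
\[
\|E_{[0,1]}f\|_{L^p(w_B)}\le C\Big(\sum_{|I|=R^{-1}}\|E_If\|_{L^p(w_B)}^2\Big)^{1/2}.
\]
\end{thm}

\begin{cor}\label{cor}
For every finite $\mathcal S\subset\R$,
\[
J_{s,n}(\mathcal S)\le C_n|\mathcal S|^s\ \text{ if }s<\tfrac{n(n+1)}2,\qquad
J_{s,n}(\mathcal S)\le C_{n,\ep}|\mathcal S|^{2s-\frac{n(n+1)}2+\ep}\ \text{ if }s\ge\tfrac{n(n+1)}2 .
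\]
\end{cor}

For $p>n(n+1)$ a power of $R$ is necessary, so the range in Theorem \ref{thm:dec} is sharp up to its endpoint. The case of the parabola is a recent theorem of Du \cite{Du}; see \cite{Hyp} for hypersurfaces. The bounds of \cite{BDG,Woo} for sets of integers carry a factor $(\diam\mathcal S)^\ep$. That this may be replaced by $|\mathcal S|^\ep$ is the diameter-free conjecture of Mudgal and Wooley (see \cite[Conjecture 1.2]{CDWa}), proved for $n=2$ by Cushman, Demeter, and Wu \cite{CDWa}. To our knowledge, Theorem \ref{thm:dec} and Corollary \ref{cor} are new for every $n\ge3$.

The key step is a critical decoupling inequality whose loss depends only on the number of arcs. Call $\ga$ \emph{normalized} if its $C^n$ distance to $\ga_\circ(t)=(t,t^2/2!,\dots,t^n/n!)$ is at most a small constant $c_n$. Given parameters $A,\Lambda\ge1$, put
\[
K_I=|I|\operatorname{conv}(\pm\ga'(I)),\qquad \Theta_I=\ga(I)+AK_I .
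\]
These sets increase with $I$. Call a family of intervals \emph{separated} if distinct members satisfy $\dist(I,J)\ge\Lambda\max(|I|,|J|)$.

\begin{prop}\label{prop:key}
Let $n\ge1$, $p=n(n+1)$, and $\Lambda\ge\Lambda_0(n,A)$. Let $\ga$ be normalized, let $\theta$ range over a separated family of $m$ intervals of arbitrary lengths, and let $f_\theta$ be Schwartz functions with Fourier support in $\Theta_\theta$. Then
\begin{equation}\label{eq:key}
\Big\|\sum_\theta f_\theta\Big\|_p\le C_{n,A,\ep}\,m^\ep\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2}\qquad(\ep>0).
\end{equation}
\end{prop}

For the parabola, see \cite[Theorem 1.5]{CDWb}. To prove the proposition we arrange the arcs in a tree. Where lengths shrink at a steady rate along the tree, we use the iteration of Guo, Li, Yung, and Zorin-Kranich \cite{GLYZ}, which is modelled on \cite{Woo}. If this happens nowhere, lengths shrink so quickly that a counting argument suffices. The factor $m^\ep$ is then removed below the critical exponent by a high--low argument in the spirit of \cite{GMW}, using sector projections as in \cite{CDWa}.

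\subsection*{Notation}
We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$. The constant may depend on $\ga,n,p,A$, and on $\Lambda$ except in estimates that determine how large $\Lambda$ must be. We always take $\Lambda$ large in terms of $n$ and $A$. We write $X\lessapprox Y$ if $X\le C_\ep m^\ep Y$ for all $\ep>0$. The \emph{spectrum} of a function is its Fourier support, \emph{hull} means convex hull, and $c(I)$ is the center of $I$.

\section{Non-degenerate curves: rescaling and first reductions}\label{sec:prelim}

To \emph{rescale} $I=[a,a+\ell]$ to $[0,1]$ is to replace $\ga$ by $L^{-1}(\ga(a+\ell t)-\ga(a))$, where $L$ has columns $\ell^j\ga^{(j)}(a)$. This respects the sets $\Theta_J$. By Taylor's theorem, the $C^n$ distance from the new curve to $\ga_\circ$ is $O(\operatorname{osc}_I\ga^{(n)})$. So short arcs of a non-degenerate curve become normalized, and arcs of a normalized curve stay within $O(c_n)$ of $\ga_\circ$. We take $c_1\ge c_2\ge\cdots$ small enough that the geometric estimates below hold for all such curves.

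For $l\le n$, let $\det_l$ be the determinant of the first $l$ coordinates. If $u_1<\dots<u_l$, then
\begin{equation}\label{eq:det}
\det\nolimits_l(\ga'(u_1),\dots,\ga'(u_l))\approx\prod_{i<j}(u_j-u_i).
\end{equation}
Indeed, \cite[\S4.1]{GGPRY} expresses the left side as the integral of $\det_l(\ga'(w_1),\dots,\ga^{(l)}(w_l))=1+O(c_n)$ against a non-negative measure whose mass is a constant multiple of the right side.

Let $\|y\|_I=|I|\sup_I|y\cdot\ga'|$, the norm dual to $K_I$. By rescaling, for every $t\in I$,
\begin{equation}\label{eq:norm}
\|y\|_I\approx\int_I|y\cdot\ga'|\approx\sum_{j=1}^n|I|^j|y\cdot\ga^{(j)}(t)|\gtrsim|I|^n|y|.
\end{equation}
In particular $K_I\supset B(0,c|I|^n)$. If $F$ has spectrum in $\Theta_I$, its Peetre maximal function
\[
F^*(x)=\sup_y|F(x+y)|(1+\|y\|_I)^{-n}
\]
satisfies $\|F^*\|_p\lesssim\|F\|_p$ for $p\ge2$. Differentiating a reproducing kernel also gives
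\begin{equation}\label{eq:lip}
\big||F(x+y+v)|-|F(x+y)|\big|\lesssim\|v\|_I(1+\|y\|_I+\|v\|_I)^nF^*(x).
\end{equation}

Now let $\ga$ be normalized, and let $\theta$ range over a separated family of intervals of length $\delta$. Let $f_\theta$ be Schwartz with spectrum in $\ga(\theta)+B(0,A\delta^n)$, and put $f=\sum f_\theta$ and $S=(\sum|f_\theta|^2)^{1/2}$. Theorems \ref{thm:sq} and \ref{thm:dec} follow, respectively, from
\begin{equation}\label{eq:goal}
\|f\|_p\lesssim\|S\|_p\qquad\text{and}\qquad\|f\|_p\lesssim\Big(\sum\|f_\theta\|_p^2\Big)^{1/2}.
\end{equation}
To see this we may assume $R$ is large. Cut the given curve into $O(1)$ arcs that rescale to normalized curves, and split the dissection into $O(1)$ separated families. Multiply each extension by $\varphi(R^{-n}(x-z))$, where $\varphi\ne0$ is Schwartz with spectrum in the unit ball. Apply \eqref{eq:goal} and integrate its $p$-th power against $w_B(z)\,dz$, using Minkowski's inequality in the second case.

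Finally, let $e_{a,b}$ be the sum of all products of $a$ functions $f_\theta$ and $b$ functions $\overline{f_\theta}$, with all $a+b$ indices distinct. Power sums of degree $j\ge2$ are at most $S^j$, so inclusion--exclusion gives $a!\,b!\,e_{a,b}=f^a\bar f^b+O(S^2(|f|+S)^{a+b-2})$; compare \cite{GPRY}. Hence
\begin{equation}\label{eq:newton}
|e_{a,b}|\lesssim(|f|+S)^{a+b},\qquad|f|^a\lesssim|e_{a,0}|+S^a.
\end{equation}

\section{Proof of Theorem \ref{thm:sq}(a): real exponents up to $2n$}

Even exponents are covered by \cite{GGPRY}. Freezing the last coordinates of $x$ lowers the dimension, so we may assume $2n-2<p<2n$. Put $\beta=n-p/2\in(0,1)$. We will prove an $L^{2n}$ estimate against a weight $W^{-2\beta}$, where $W$ is a mild enlargement of $S$.

For a tuple $\vec\theta=(\theta_1<\dots<\theta_n)$ let $F_{\vec\theta}=\prod_jf_{\theta_j}$. Among the hulls of the sets $\theta_i\cup\theta_{i+1}$, let $\tau=\tau(\vec\theta)$ be one that minimizes $\prod_j\diam(\tau\cup\theta_j)$. For the hull $\tau$ of any two of our intervals, put
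\[
|y|_\tau=\frac{\delta}{|\tau|}\|y\|_\tau,\qquad S_\tau^2=\sum_{\theta\subset\tau}|f_\theta|^2,\qquad
W_\tau(x)=\sup_y\frac{S_\tau(x+y)}{(1+|y|_\tau)^{n+1}},\qquad W=\max_\tau W_\tau .
\]
We need two lemmas, proved at the end of the section.

\begin{lem}\label{lem:overlap}
For $L\ge1$, the sets $\Omega_{\vec\theta}(L)=\ga(\theta_1)+\dots+\ga(\theta_n)+L\delta|\tau|^{-1}K_\tau$, where $\tau=\tau(\vec\theta)$, have overlap $O(L^{n(n+1)})$.
\end{lem}

\begin{lem}\label{lem:W}
We have $\|W\|_p\lesssim\|S\|_p$.
\end{lem}

Let $\phi_\tau$ be a smooth probability density adapted to, and supported in, $\{|y|_\tau\le1\}$. Fix $\lambda>0$ and put $\chi_\tau=\mathbf 1_{\{W_\tau\le2^{n+1}\lambda\}}*\phi_\tau$. Since $W_\tau(x+y)\le(1+|y|_\tau)^{n+1}W_\tau(x)$, every $\chi_\tau$ equals $1$ on $\{W\le\lambda\}$. A dyadic decomposition of $\widehat\phi_\tau$ gives $\chi_\tau=\sum_{k\ge0}\chi_{\tau,k}$, where $\chi_{\tau,k}$ has spectrum in $C2^k\delta|\tau|^{-1}K_\tau$. The same inequality for $W_\tau$ and the rapid decay of the kernels give
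\[
|\chi_{\tau,k}|\lesssim_N2^{-Nk}\min(1,\lambda/W_\tau).
\]
The function $\chi_{\tau(\vec\theta),k}F_{\vec\theta}$ has spectrum in $\Omega_{\vec\theta}(C2^k)$. We apply Plancherel's theorem and Lemma \ref{lem:overlap} for each $k$ and sum, obtaining
\[
\int_{\{W\le\lambda\}}|e_{n,0}|^2\le\int\Big|\sum_{\vec\theta}\chi_{\tau(\vec\theta)}F_{\vec\theta}\Big|^2\lesssim\sum_{\vec\theta}\int|F_{\vec\theta}|^2\min(1,\lambda/S_{\tau(\vec\theta)})^2 .
\]
Integrate against $\lambda^{-2\beta-1}d\lambda$. If $\tau$ denotes the hull of $\theta\cup\theta'$, then for fixed $\theta$ we have $\sum_{\theta'>\theta}|f_{\theta'}|^2S_\tau^{-2\beta}\le\int_0^{S^2}u^{-\beta}du$. Therefore
\[
\int|e_{n,0}|^2W^{-2\beta}\lesssim\int\sum_{\vec\theta}|F_{\vec\theta}|^2S_{\tau(\vec\theta)}^{-2\beta}\lesssim\int S^{2n-2\beta}=\int S^p.
\]
By H\"older's inequality and Lemma \ref{lem:W},
\[
\int|e_{n,0}|^{p/n}\le\Big(\int|e_{n,0}|^2W^{-2\beta}\Big)^{\frac p{2n}}\Big(\int W^p\Big)^{1-\frac p{2n}}\lesssim\int S^p,
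\]
and \eqref{eq:newton} gives part (a).

\begin{proof}[Proof of Lemma \ref{lem:overlap}]
Suppose the sets for $\vec\theta$ and $\vec\theta'$ meet, and put $\tau'=\tau(\vec\theta')$. After a small perturbation, there are distinct points $t_j\in\theta_j$, $t_j'\in\theta_j'$ with
\[
v:=\sum_j(\ga(t_j)-\ga(t_j'))\in3L\delta\operatorname{conv}(\pm\ga'(\tau\cup\tau')).
\]
Let $J_j$ be the interval between $t_j$ and $t_j'$. It suffices to show $|J_j|\lesssim L^{n+1}\delta$ for all $j$.

As in \cite{GGPRY}, write $v=\int\ga'\,\Xi$ with $\Xi=\sum_j\operatorname{sgn}(t_j-t_j')\mathbf 1_{J_j}$. Both sequences increase, so overlapping $J_j$ carry the same sign. Cut the measure $|\Xi|\,dt$, from left to right, into pieces of masses $|J_1|,\dots,|J_n|$. The $j$-th piece lives on a subinterval of $J_j$ of length at least $|J_j|/n$. Let $V_j$ be the integral of $\ga'$ against it, so that $v=\sum\pm V_j$, and let $D_{ij}=\diam(J_i\cup J_j)$. By \eqref{eq:det},
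\[
\det(V_1,\dots,V_n)\gtrsim\prod_j|J_j|\prod_{i<j}D_{ij}.
\]
Put $\Pi(\sigma)=\prod_j\diam(\sigma\cup J_j)$; by symmetry assume $\Pi(\tau)\ge\Pi(\tau')$. Replacing $V_k$ by $v$ changes the determinant only by a sign, so the upper bound in \eqref{eq:det} gives, for every $k$,
\begin{equation}\label{eq:cramer}
|J_k|\,\rho_k\prod_{j\ne k}D_{jk}\lesssim L\delta\,\Pi(\tau),\qquad\rho_k:=\min_{\sigma\in\{\tau,\tau'\}}\diam(\sigma\cup J_k)\ge|J_k|.
\end{equation}

If $|J_k|\ge\diam(\tau\cup\theta_k)$, then $\Pi(\tau)\lesssim|J_k|\prod_{j\ne k}D_{jk}$, and \eqref{eq:cramer} gives $|J_k|\lesssim L\delta$. Thus $\diam(\tau\cup J_k)\lesssim L\diam(\tau\cup\theta_k)$ for every $k$. Now let $J_k$ be the longest interval, and let $d=\min_{j\ne k}|t_j-t_k|$. By the minimality of $\tau$,
\[
\Pi(\tau)\lesssim L^n\prod_j\diam(\tau\cup\theta_j)\lesssim L^nd\prod_{j\ne k}D_{jk}.
\]
Each of $\tau,\tau'$ meets some $J_j$ with $j\ne k$, so $d\le\rho_k+|J_k|\le2\rho_k$. Now \eqref{eq:cramer} gives $|J_k|\lesssim L^{n+1}\delta$.
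\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:W}]
Given $\theta\subset\tau$, write $y=h\mathbf e_1+v$ with $v\cdot\ga'(c(\theta))=0$. Then $\delta|h|+|v|_\tau\lesssim|y|_\tau$. The term $j=1$ in \eqref{eq:norm} vanishes for $v$, so $\|v\|_\theta\lesssim(\delta/|\tau|)^2\|v\|_\tau\lesssim(\delta/|\tau|)|y|_\tau$. As a function of $x_1$, $f_\theta$ has spectrum in an interval of length $O(\delta)$. Together with \eqref{eq:lip}, this gives
\[
\frac{|f_\theta(x+y)|^2}{(1+|y|_\tau)^{2n+2}}\lesssim\int|f_\theta(x+u\mathbf e_1)|^2\frac{\delta\,du}{1+\delta^2u^2}+\frac{\delta^2}{|\tau|^2}f_\theta^*(x)^2 .
\]
There are at most $|\tau|/\delta$ intervals $\theta\subset\tau$. So $W^2$ is dominated by a fixed average of translates of $S^2$, plus $\max_\theta(f_\theta^*)^2$. Finally $\sum\|f_\theta^*\|_p^p\lesssim\sum\|f_\theta\|_p^p\le\|S\|_p^p$.
\end{proof}

\section{Proof of Theorem \ref{thm:sq}(b): cancelling the off-diagonal solutions}

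Put $s=n+1\ge7$. All off-diagonal solutions in $2s$ variables interlace in the same way; for $n=2$ this fact is central to \cite{CDWa}. We will find a function $Z$ such that these solutions enter $\int|Z|^2$ with a \emph{negative} coefficient. Since $\int|Z|^2\ge0$, this bounds their contribution from above.

Write $f_\theta^+=f_\theta$ and $f_\theta^-=\overline{f_\theta}$. For a word $u\in\{+,-\}^s$ put
\[
X_u=\sum_{\theta_1<\dots<\theta_s}f_{\theta_1}^{u_1}\cdots f_{\theta_s}^{u_s}.
\]
In a monomial of $X_u\overline{X_v}$, each interval occurs at most twice. The \emph{pattern} of the monomial lists its signs in the order of the intervals, with two signs at the same interval merged into one unordered double letter. Let $Y_\pi$ be the sum of all monomials with pattern $\pi$, and let $\bar\pi$ be $\pi$ with all signs reversed. Let $Z$ be a real combination of words $X_u$ having the same number of minus signs. Then
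\[
|Z|^2=\sum_\pi c_\pi(Z)Y_\pi,\qquad c_{\bar\pi}(Z)=c_\pi(Z),
\]
where each $\pi$ has $s$ signs of each kind. Consider the word of length $2s$
\[
w=+--++--++\cdots .
\]

\begin{lem}\label{lem:pattern}
For such $\pi$, we have $\int Y_\pi=0$ unless $\pi$ is obtained from $w$ or $\bar w$ by merging some (possibly no) pairs of adjacent letters.
\end{lem}

\begin{proof}
If a monomial has nonzero integral, its intervals contain distinct points $t_1<\dots<t_s$ (for the signs $+$) and $t_1'<\dots<t_s'$ (for the signs $-$) with $|\int\ga'\,\Xi|\le3sA\delta^n$. Here $\Xi$ and $J_k$ are as in the proof of Lemma \ref{lem:overlap}. If $t_k$ and $t_k'$ share an interval for every $k$, the pattern is $w$ merged in pairs. If the signs of $t_k-t_k'$ alternate, the points are ordered as $w$ or $\bar w$.

In the remaining case some $|J_k|\ge\Lambda\delta$, and $\Xi$ changes sign across only $l\le n-1$ points $z_1,\dots,z_l$. By \eqref{eq:det}, the function $y\cdot\ga'(t)=\pm\det_{l+1}(\ga'(z_1),\dots,\ga'(z_l),\ga'(t))$ satisfies $(y\cdot\ga')\,\Xi\ge0$. Then \eqref{eq:norm} gives $3sA\delta^n|y|\ge\int_{J_k}|y\cdot\ga'|\gtrsim(\Lambda\delta)^n|y|$, which is false for large $\Lambda$.
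\end{proof}

\begin{lem}\label{lem:ties}
With $p=2s$, we have
\[
\int|Z|^2=c_w(Z)\int(Y_w+Y_{\bar w})+O_Z\big(\|S\|_p^2(\|f\|_p+\|S\|_p)^{p-2}\big).
\]
\end{lem}

\begin{proof}
Consider patterns with at least one double letter. Call two of them equivalent if they differ by permuting single letters within the stretches into which the double letters divide them. A class contains at most one pattern obtained from $w$ and at most one from $\bar w$. If it contains both, they are conjugate and have the same coefficient. By Lemma \ref{lem:pattern}, the class therefore contributes a bounded multiple of $\int\sum_\pi Y_\pi$, summed over the entire class.

Once the intervals of the double letters are fixed, this sum factors into the double letters and sums $e_{a,b}$, one for each stretch. Put $f^\sharp=\sup_J|\sum_{\theta\subset J}f_\theta|$, over all intervals $J$. By \eqref{eq:newton}, $|\sum_\pi Y_\pi|\lesssim S^2(f^\sharp+S)^{p-2}$. In the variable $x_1$ the $f_\theta$ have disjoint, ordered spectra. So $\|f^\sharp\|_p\lesssim\|f\|_p$ by the Carleson--Hunt theorem \cite{Hun}, which states that the maximal partial Fourier integral is bounded on $L^p(\R)$ for $1<p<\infty$.
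\end{proof}

\begin{lem}\label{lem:cert}
For $s\ge7$ there is a $Z$ with $c_w(Z)<0$.
\end{lem}

We have $X_{+\cdots+}=e_{s,0}$ and $c_w(e_{s,0})=1$. So in $|c_w(Z)|\int|e_{s,0}|^2+\int|Z|^2$ the main terms from Lemma \ref{lem:ties} cancel. With \eqref{eq:newton} we obtain $\|f\|_p^p\lesssim\|S\|_p^2(\|f\|_p+\|S\|_p)^{p-2}$, which gives part (b).

\begin{proof}[Proof of Lemma \ref{lem:cert}]
We use words with two minus signs. Label such a word by $x=(x_1,x_2)$, the numbers of plus signs preceding them, and let $Z=\sum z_xX_x$ involve only labels with $x_1\equiv x_2\pmod 2$. Then $c_w(Z)$ is the sum of $z_uz_v$ over all ways of splitting $w$ into subsequences $u$ and $\bar v$. A splitting is a choice of two minus signs of $w$ (for $u$) and two plus signs (for $\bar v$).

The word $w$ consists of runs of equal signs, numbered $0,\dots,s$. Runs $0$ and $s$ have length one and the others have length two. A letter in run $r$ is preceded by exactly $r$ letters of the opposite sign. If it is chosen, its label entry is $r$ minus the number of earlier chosen letters of the opposite sign. Let $m(r,r')$ count the unordered pairs of distinct letters, one from run $r$ and one from run $r'$. The four chosen letters have one of three shapes, where $\{a,b\}=\{+,-\}$.
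\begin{itemize}
\item $abab$. Each label has entries of opposite parity, so there is no contribution.
\item $abba$. The outer label $x$ and inner label $y$ have the same parity, and $x_1\le y_1\le y_2\le x_2$. There are $m(x_1,x_2+2)\,m(y_1+1,y_2+1)$ such choices.
\item $aabb$. The left label $x$ and right label $y$ have opposite parity, and $x_2\le y_1+1$. There are $m(x_1,x_2)\,m(y_1+2,y_2+2)$ such choices.
\end{itemize}
Let $\kappa\in\{1,2\}$ be the length of run $7$. We take the following ten nonzero coefficients.
\[
\begin{array}{c|rrrrr|rrrrr}
x_1x_2&22&44&02&24&04&11&33&13&35&15\\\hline
z_x&1&1&1&1&-1&-1&-1&-1&-1&1\\\hline
m(x_1,x_2+2)&4&4&2&4&2&4&4&4&2\kappa&2\kappa\\
m(x_1+1,x_2+1)&1&1&4&4&4&1&1&4&4&4\\
m(x_1,x_2)&1&1&2&4&2&1&1&4&4&4\\
m(x_1+2,x_2+2)&1&1&4&4&4&1&1&4&2\kappa&2\kappa
\end{array}
\]
Listed by outer label, the shape $abba$ contributes
\[
4+4+10+24-12+4+4+24+10\kappa-12\kappa=62-2\kappa .
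\]
Listed by the entry $x_2=1,\dots,5$ of the left label, the shape $aabb$ contributes
\[
(-1)\cdot6+3\cdot(-6)+(-5)\cdot6+3\cdot(-1-2\kappa)+0\cdot1=-57-6\kappa .
\]
Hence $c_w(Z)=5-8\kappa<0$.
\end{proof}

\section{Proof of Proposition \ref{prop:key} on arcs of arbitrary lengths}

We use induction on $n$; the case $n=1$ is Plancherel's theorem. Let $n\ge2$, fix $A$ and $\Lambda$, and call the intervals $\theta$ \emph{leaves}. Let $\eta\le1/2$ be the infimum of the exponents $\ep$ for which \eqref{eq:key} holds uniformly over normalized curves. Suppose that $\eta>0$. We will find $0<c<\eta$ such that, if there are $m$ leaves and each $\|f_\theta\|_p\le1$, then $f=\sum f_\theta$ satisfies
\begin{equation}\label{eq:save}
\|f\|_p\lessapprox m^{1/2+\eta-c}.
\end{equation}
Sorting general $f_\theta$ by the dyadic size of their norms then contradicts the definition of $\eta$.

\subsection{A tree of separated intervals}

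\begin{lem}\label{lem:cluster}
Let the members of a separated family have weights in $(0,\mu]$, with total at most $Q\mu$, where $Q\ge1$. They can be partitioned into groups of weight at most $\mu$, and the groups colored with $O(1)$ colors, so that the hulls $G$ of the groups of each color are separated. Moreover, if $G$ ranges over one color and $F_G$ has spectrum in $\Theta_G$, then
\begin{equation}\label{eq:LP}
\Big\|\sum F_G\Big\|_r\lesssim_rQ\,\Big\|\Big(\sum|F_G|^2\Big)^{1/2}\Big\|_r\qquad(2\le r<\infty).
\end{equation}
\end{lem}

\begin{proof}
We may assume the total weight exceeds $\mu$. Let $\rho(t)$ be the least radius such that the centers within that distance of $t$ have total weight greater than $\mu$. This function is positive and $1$-Lipschitz. Put $\kappa=1/(100\Lambda)$. Each $I$ with $|I|\ge\kappa\rho(c(I))$ forms its own group; these groups share one color, and we put $\tilde G=I$.

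Group the other intervals by the integers $j,k$ for which $2^{-j}\le\rho(c(I))<2^{1-j}$ and $c(I)\in\kappa2^{-j}[k,k+1)$. Such a group has weight at most $\mu$ and lies in $\tilde G=\kappa2^{-j}[k-1,k+2]$. Color it by $j$ mod $3$ and $k$ mod $\lceil6\Lambda\rceil$. The $\tilde G$ of one color are separated; for different $j$ this follows from the Lipschitz bound.

Mark the centers at which the cumulative weight first reaches $\mu,2\mu,\dots$. There are at most $Q$ marks, and every $t$ is within $\rho(t)$ of one. So each $\tilde G$ can be assigned a mark $z$ at distance $O(|\tilde G|)$. For one color and one mark, the first coordinates of the sets $\Theta_G$ lie in disjoint intervals $\omega_G$ with $\dist(\omega_G,\ga_1(z))\lesssim|\omega_G|$. Each dyadic annulus about $\ga_1(z)$ meets $O(1)$ of them. By the Marcinkiewicz theorem, $\sum\pm\mathbf 1_{\omega_G}$ is an $L^r$ multiplier, uniformly in the signs. Khintchine's inequality and a sum over the marks give \eqref{eq:LP}.
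\end{proof}

We will choose an integer $U$, and then a much larger integer $N$, in terms of $n$ and $\eta$. Let $m$ be large and $Q=m^{1/N}$. Starting from the family of all leaves, repeatedly split each group having $s\ge Q$ leaves by Lemma \ref{lem:cluster}, with unit weights and $\mu=s/Q$. For a given leaf, let $I_0\supset\dots\supset I_M$ be the hulls of the successive groups containing it, so $M\le N$. Let $s_i$ be the power of two such that the $i$-th group has size in $[s_i,2s_i)$, and put $\ell_i=\log(|I_{i-1}|/|I_i|)$. Call the index $i$ \emph{steady} if
\[
2\le i\le M-U\quad\text{and}\quad\ell_{i+j}\le2\ell_i\ \text{ for }1\le j\le U.
\]

The \emph{type} of the leaf records $M$, the $s_i$, the colors of its groups, and its set of steady indices. There are $\lessapprox1$ types, so we may retain the leaves of just one type. Let $\G_i$ be the family of their hulls $I_i$. It is separated and has at most $m/s_i$ members. Each has at most $2s_i/s_{i+1}$ children in $\G_{i+1}$, and $s_{i+1}\le2s_i/Q$. Let $f_I$ be the sum over retained leaves in $I$. By the definition of $\eta$,
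\begin{equation}\label{eq:triv}
\max_{I\in\G_i}\|f_I\|_p\lessapprox s_i^{1/2+\eta},\qquad\|f\|_p\lessapprox(m/s_i)^{1/2+\eta}\max_{I\in\G_i}\|f_I\|_p .
\end{equation}
So \eqref{eq:save} follows if we save a power of $Q$ in the first inequality for a single $i$.

If some $s_{i+1}\le s_iQ^{-2/\eta}$, then \eqref{eq:LP} gives $\|f_I\|_p\lessapprox Qs_i^{1/2}s_{i+1}^\eta\le Q^{-1}s_i^{1/2+\eta}$, and we are done. We therefore assume that $2s_i/s_{i+1}\le b:=2Q^{2/\eta}$ for all $i<M$.

\subsection{The case of a steady index}

Let $i$ be steady, and fix $I_{i-2}\in\G_{i-2}$. Pointwise,
\[
|f_{I_{i-2}}|\le\max_{I'}|f_{I'}|+b^2\max_{I,J}\min(|f_I|,|f_J|),
\]
where $I'$ runs over the children of $I_{i-2}$, and $I,J\in\G_i$ lie in different children. The first term has norm $\lessapprox s_{i-2}^{1/2}s_{i-1}^\eta\lesssim Q^{-\eta}s_{i-2}^{1/2+\eta}$. There are at most $b^4$ pairs $I,J$, so it suffices to show
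\begin{equation}\label{eq:broad}
\|\min(|f_I|,|f_J|)\|_p\lessapprox b^{-6}Q^{-1}s_i^{1/2+\eta}.
\end{equation}

Rescale the hull of $I\cup J$ to $[0,1]$, and put $\delta=\min(|I|,|J|)$. The parents of $I$ and $J$ now have length at most $1/\Lambda$, so $e^{-\ell_i}\ge\delta$ on both sides. Since $i$ is steady, members of $\G_{i+j}$ inside $I\cup J$ have length at least $\delta^{1+2j}$ for $0\le j\le U$.

For a set $X$ of retained leaves write $f_X=\sum_{\theta\in X}f_\theta$ and $[X]^2=\sum_{\theta\in X}\|f_\theta\|_p^2$. A \emph{block of order $u>0$} is such a set, inside $I$ or inside $J$, whose hull has length at most $\delta^u$. For $0\le l<n$ put $p_l=l(l+1)$, and let $\B_l(u)$ be the least constant such that
\[
\int|f_X|^{p_l}|f_Y|^{p-p_l}\le\big(\B_l(u)s_i^\eta\big)^p[X]^{p_l}[Y]^{p-p_l}.
\]
Here $Y$ is any block of order $u$, $X$ is any set on the other side, and the $f_\theta$ are arbitrary Schwartz functions with spectrum in $\Theta_\theta$. H\"older's inequality gives $\B_l(u)\lessapprox1$. By separation, a block of order $u\ge1+2j$ lies in one member of $\G_{i+j}$, so it has $\lesssim s_iQ^{-j}$ leaves. Thus
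\begin{equation}\label{eq:B0}
\B_0(u)\lessapprox Q^{-\eta(u-3)/2}\qquad(0<u\le2U).
\end{equation}

\begin{lem}\label{lem:iter}
Let $1\le l<n$, $\alpha=1/(n-l+1)$, and $u'=u(n-l+1)/l$. Then
\[
\B_l(u)\lessapprox\B_{n-l}(u')^\alpha\,\B_{l-1}(u)^{1-\alpha}+Q^{-2\eta U/p}.
\]
\end{lem}

\begin{proof}
Say $Y\subset I$ and $X\subset J$. If $X$ is a block of order $u'$, the first term results from H\"older's inequality and the identity $p_l=\alpha(p-p_{n-l})+(1-\alpha)p_{l-1}$. If $X$ is a single leaf, H\"older's inequality gives the constant $\lessapprox s_i^{-\eta p_l/p}\lesssim Q^{-2\eta U/p}$, since $s_i\gtrsim Q^U$.

We reduce to these two cases, and may assume $\delta^{u'}<|J|$. Let each leaf of $X$ of length at least $\delta^{u'}/2$ form its own piece $X'$. Group the other leaves into pieces $X'$ contained in boundedly overlapping subintervals of $J$ of length $\delta^{u'}$. In both cases let $J'$ be the interval attached to $X'$. These intervals fall into $O(1)$ separated families.

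Take $t_0$ in the hull of $Y$, and let $\pi$ be the orthogonal projection onto $H=\{\ga'(t_0),\dots,\ga^{(n-l)}(t_0)\}^\perp$. For $t\in J$,
\[
|\det(\ga'(t_0),\dots,\ga^{(n-l)}(t_0),\ga'(t),\dots,\ga^{(l)}(t))|\approx1,
\]
because for $\ga_\circ$ this is a nonzero multiple of $|t-t_0|^{l(n-l)}$. So $\pi\ga$ is uniformly non-degenerate on $J$, with bounded $C^{l+1}$ norm. Since $|J|\le1/\Lambda$, it rescales to a normalized curve in $H$.

Put $r=\delta^{u(n-l+1)}=\delta^{u'l}$. On each translate of $H$, Taylor's theorem shows that $f_Y$ has spectrum in a ball of radius $O(r)$. Tile the translate by cubes $\Box$ of side $1/r$, and take Schwartz functions $\phi_\Box$ adapted to $\Box$, with $|\phi_\Box|\ge1$ on $\Box$ and spectrum in $B(0,r)$. Then
\[
\sum_\Box|\phi_\Box|^{p_l}\sup_\Box|f_Y|^{p-p_l}\lesssim|f_Y|^{p-p_l}*\nu
\]
for a probability measure $\nu$ on $H$. As $|J'|^l\gtrsim r$, the spectrum of $f_{X'}\phi_\Box$ lies in $\pi\ga(J')+(A+C_n)\pi K_{J'}$. We may assume $\Lambda\ge\Lambda_0(l,A+C_n)$, and apply Proposition \ref{prop:key} in dimension $l$ to $f_X\phi_\Box$. Summing over cubes and translates with Minkowski's inequality, we get
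\[
\Big(\int|f_X|^{p_l}|f_Y|^{p-p_l}\Big)^{2/p_l}\lessapprox\sum_{X'}\Big(\int|f_{X'}|^{p_l}\big(|f_Y|^{p-p_l}*\nu\big)\Big)^{2/p_l}.
\]
The two special cases apply to each $X'$ and each translate of $f_Y$, and $\sum[X']^2=[X]^2$.
\end{proof}

Define $a_0(T)=1$ for all $T\ge0$, and for $1\le l<n$ put
\[
a_l(0)=0,\qquad a_l(T+1)=\frac1l\,a_{n-l}(T)+\frac{n-l}{n-l+1}\,a_{l-1}(T).
\]
Summing the recursion gives $\sum_{l=1}^{n-1}a_l(T)=T(n-1)/n$. Choose an integer $T_0$ with $\eta(T_0/n-3)/2\ge12/\eta+1$, and set $U=pT_0n^{T_0}$. By \eqref{eq:B0}, Lemma \ref{lem:iter}, and induction on $T\le T_0$,
\[
\B_l(u)\lessapprox Q^{-\eta(a_l(T)u-3)/2}\qquad(0<u\le n^{T_0-T}).
\]
Some $l\ge1$ has $a_l(T_0)\ge T_0/n$, and for it $\B_l(1)\lessapprox b^{-6}Q^{-1}$. The leaves in the shorter of $I,J$ form a block of order $1$, so \eqref{eq:broad} follows.

\subsection{The case of no steady index}

In this subsection, exponents in factors $Q^C$ do not depend on $N$. At the cost of a factor $b$, we keep only one member of $\G_1$, and we rescale it to $[0,1]$. Along the branch of any retained leaf, put $\lambda_i=\max(\ell_2,\dots,\ell_i)$. As no index is steady, $\lambda_{i+U}\ge2\lambda_i$ for $2\le i\le M-U$. Hence $\lambda_i\le\log(1/|I_i|)\le2U\lambda_i$, and with $V=U\lceil\log_2(4U)\rceil$,
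\begin{equation}\label{eq:lac}
|I_{i+V}|\le|I_i|^2\qquad(2\le i\le M-V).
\end{equation}

Let $q=p/2$, an integer, and put $g_i=\sum_{I\in\G_i}|f_I|^2$. Suppose $i\ge1$ and $j:=i+1+V\le M$. Then $h:=g_i-g_{i+1}=\sum f_\tau\overline{f_{\tau'}}$, summed over the pairs $\tau,\tau'\in\G_j$ lying in different children of one $I\in\G_i$. For such a pair put $d=|c(\tau)-c(\tau')|\le|I|$. By separation and \eqref{eq:lac}, $|\tau|,|\tau'|\le d^2$. So the spectrum of $f_\tau\overline{f_{\tau'}}$ is within $O(Ad^2)$ of $\pm d\,\ga'(c(\tau))$.

Expand $\int h^q$, and in each nonzero term single out a pair with the largest $d$. We claim that the other $q-1$ pairs determine the interval $I\in\G_i$ containing it. Indeed, two candidates with $d\ge\tilde d$, lying in $I$ and $\tilde I$, satisfy
\[
\pm d\,\ga'(c(\tau))\pm\tilde d\,\ga'(c(\tilde\tau))=O(Ad^2).
\]
Taking $\det_2$ against $\ga'(c(\tilde\tau))$ gives $|c(\tau)-c(\tilde\tau)|\lesssim Ad\le A|I|$, so $I=\tilde I$.

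Let $\sigma_I$ be the sum of $|f_\tau f_{\tau'}|$ over the pairs in $I$. The claim gives
\[
\Big|\int h^q\Big|\le q\int\Big(\sum_I\sigma_I\Big)^{q-1}\max_I\sigma_I\lesssim Q^C\int g_j^{q-1}\max_{\tau\in\G_j}|f_\tau|^2\lesssim\int g_j^q+Q^{Cq}\sum_{\tau\in\G_j}\|f_\tau\|_p^p .
\]
Since $h\ge-g_{i+1}$, we have $|h|^q\le h^q+2g_{i+1}^q$. Using \eqref{eq:triv} and $s_j\le s_i$, we find
\[
\|g_i\|_q\lessapprox\|g_{i+1}\|_q+\|g_j\|_q+Q^C(m/s_i)^{2/p}s_i^{1+2\eta}.
\]
For $i\ge M-V$ we have $s_i\lesssim Q^C$, so $\|g_i\|_q\lesssim Q^Cm$ by Cauchy--Schwarz. Downward induction therefore gives, for all $i\ge1$,
\begin{equation}\label{eq:gi}
\|g_i\|_q\lessapprox Q^C\big(m+(m/s_i)^{2/p}s_i^{1+2\eta}\big).
\end{equation}

The first coordinates of the sets $\Theta_I$, $I\in\G_i$, lie in disjoint intervals. Let $P_I$ be the corresponding Fourier projections. The map $(F_I)\mapsto\sum P_IF_I$ from $L^r(\ell^2)$ to $L^r$ has norm $1$ for $r=2$. For $2<r<\infty$ it has norm $\lesssim_r(m/s_i)^{1/2}$, by the vector-valued bound for the Hilbert transform. Interpolating with large $r$ and using \eqref{eq:gi},
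\[
\|f\|_p^2\lessapprox(m/s_i)^{1-2/p}\|g_i\|_q\lessapprox Q^Cm\,\big(m/s_i+s_i^{2\eta}\big).
\]
Take the first $i\ge1$ with $s_i\le m^{1-\eta}$, so that $m/s_i\lesssim bm^\eta$. As $\eta\le1/2$, we get $\|f\|_p^2\lessapprox Q^Cm^{1+2\eta-2\eta^2}$. Choosing $N\ge C/\eta^2$ gives \eqref{eq:save}, and completes the proof of Proposition \ref{prop:key}.

\section{Proof of Theorem \ref{thm:dec}: removing the loss}

By Theorem \ref{thm:sq}(a) we may assume $4<p<n(n+1)$. Put $q=p/2$. In the next two lemmas, $I$ ranges over a separated family of at most $m$ intervals, where $m\ge2$. The Schwartz function $F_I$ has spectrum in $\Theta_I$, and $F=\sum F_I$, $g=\sum|F_I|^2$.

\begin{lem}\label{lem:L4}
We have $\|F\|_4\lesssim(\log m)\|g\|_2^{1/2}$.
\end{lem}

\begin{proof}
We claim that $\int F_{I_1}F_{I_2}\overline{F_{I_3}F_{I_4}}=0$ if $I_1$ is a longest of the four intervals and $I_3,I_4\ne I_1$. Write $(\ga_1,\ga_2)$ as the graph of a function $\psi$, extended to $\R$ with $\psi''\approx1$. A nonzero integral gives $u_j\in\ga_1(I_j)$ such that, after subtracting from $\psi$ its tangent line at $u_1$,
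\[
u_1+u_2-u_3-u_4=O(A|I_1|),\qquad\psi(u_1)+\psi(u_2)-\psi(u_3)-\psi(u_4)=O(A|I_1|\Delta),
\]
where $\Delta=\max(|u_1-u_3|,|u_1-u_4|)$. We may replace $u_2$ by $u_3+u_4-u_1$ in the second relation. Its left side then has size $|u_1-u_3||u_1-u_4|\gtrsim\Lambda|I_1|\Delta$, a contradiction.

Order the intervals by increasing length, and let $F_{<I}$ be the partial sums. By the claim,
\[
\int|F|^4=\sum_I\int\big(|F_{<I}+F_I|^4-|F_{<I}|^4\big)\lesssim\int g^2+\int g\,\sup_I|F_{<I}|^2 .
\]
Let $\Gamma$ be the best constant in $\|F\|_4\le\Gamma\|g\|_2^{1/2}$ for this family. Each partial sum is a sum of dyadic blocks of indices, at most one of each size. For a fixed size, the fourth powers of the $L^4$ norms of the blocks add up to at most $\Gamma^4\int g^2$. So $\|\sup_I|F_{<I}|\|_4\lesssim\Gamma(\log m)\|g\|_2^{1/2}$, and $\Gamma^4\lesssim1+\Gamma^2\log^2m$.
\end{proof}

\begin{lem}\label{lem:gain}
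Let $X^2=\sum\|F_I\|_p^2$. There is $\vartheta=\vartheta(n,p)\in(0,1)$ with $\|F\|_p\lessapprox\|g\|_q^{\vartheta/2}X^{1-\vartheta}$.
\end{lem}

\begin{proof}
Note that $(\sum\|F_I\|_p^p)^{1/p}\le\|g\|_q^{1/2}\le X$. By pigeonholing, we may assume there are $k\le m$ functions with comparable norms, so that $X^p\approx k^{q-1}\sum\|F_I\|_p^p$. Let $\phi_I$ be a Schwartz probability density adapted to $\|\cdot\|_I$, with spectrum in $K_I$. For dyadic $\lambda$ put
\[
F_{I,\lambda}=F_I\cdot(\mathbf 1_{\{\lambda<F_I^*\le2\lambda\}}*\phi_I),\qquad F_\lambda=\sum_IF_{I,\lambda},\qquad g_\lambda=\sum_I|F_{I,\lambda}|^2 .
\]
The spectrum of $F_{I,\lambda}$ lies in $\ga(I)+(A+1)K_I$, and $\sum_\lambda g_\lambda\le g$. Since $F_I^*(x+y)\le(1+\|y\|_I)^nF_I^*(x)$,
\begin{equation}\label{eq:amp}
|F_{I,\lambda}|\lesssim\lambda\min(\lambda/F_I^*,F_I^*/\lambda)^{p}.
\end{equation}
Put $a_\lambda=\lambda^p\sum_I\int\min(\lambda/F_I^*,F_I^*/\lambda)^{2p}$. Then $k^{q-1}\sum_\lambda a_\lambda\lesssim X^p$, and $\sum_I\|F_{I,\lambda}\|_r^r\lesssim\lambda^{r-p}a_\lambda$ for $r\ge2$.

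Let $P=n(n+1)$ and $\nu=1/(q-1)$. Proposition \ref{prop:key} and Lemma \ref{lem:L4}, each with $A+1$ in place of $A$ and followed by H\"older's inequality, give
\[
\|F_\lambda\|_P^P\lessapprox k^{P/2-1}\lambda^{P-p}a_\lambda,\qquad
\|F_\lambda\|_4^4\lessapprox\int g_\lambda^2\lesssim(\lambda^{2-p}a_\lambda)^{1-\nu}\Big(\int g_\lambda^q\Big)^\nu .
\]
Write $p=4\alpha+(1-\alpha)P$ and $\vartheta=\alpha\nu$. Then $\|F_\lambda\|_p^p\lessapprox(k^{q-1}a_\lambda)^{1-\vartheta}(\int g_\lambda^q)^\vartheta$, and so $\sum_\lambda\|F_\lambda\|_p^p\lessapprox X^{p(1-\vartheta)}(\int g^q)^\vartheta$.

By \eqref{eq:amp}, at any point the values of $\lambda$ not within a factor $m$ of $\max_IF_I^*$ contribute $O(\max_IF_I^*)$ to $F$. Hence $|F|^p\lessapprox\sum_\lambda|F_\lambda|^p+\sum_I(F_I^*)^p$, and the lemma follows.
\end{proof}

We now prove the second inequality in \eqref{eq:goal}. Fix the separated family of intervals $\theta$, and let $D\in[1,\infty)$ be the best constant when $f_\theta$ may have spectrum anywhere in $\Theta_\theta$. Give $\theta$ the weight $\|f_\theta\|_p^2$, and assume the total weight is $1$. Fix a small $\mu>0$. The intervals of weight greater than $\mu$ contribute at most $\mu^{-1/2}$. Group the others by Lemma \ref{lem:cluster}, with $Q=1/\mu$, and consider one color. Let $f_G$ and $\mu_G$ be the sum and the weight of a group.

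We claim there is $c=c(p)>0$ such that any collection of these groups with all $\mu_G\le\nu$ satisfies
\begin{equation}\label{eq:disp}
\Big\|\sum|f_G|^2\Big\|_q^{1/2}\lesssim1+\nu^cD .
\end{equation}
Put $h_G=|f_G|^2-\sum_{\theta\subset G}|f_\theta|^2$, so that $\|h_G\|_q\le2D^2\mu_G$. For $\theta\ne\theta'$, every $\xi\in\Theta_\theta-\Theta_{\theta'}$ has $|\xi_1|\approx\dist(\theta,\theta')$. It follows that $h_G$ has spectrum in the double sector
\[
\big|\xi_2/\xi_1-(\ga_2'/\ga_1')(c(G))\big|\le C|G|.
\]
These sectors are disjoint, and their Fourier projections $P_G$ are uniformly bounded on $L^{2q}$. Thus $(H_G)\mapsto\sum P_GH_G$ maps $\ell^2(L^2)$ to $L^2$ and $\ell^1(L^{2q})$ to $L^{2q}$. By interpolation it maps $\ell^r(L^q)$ to $L^q$ for some $r>1$. So $\|\sum h_G\|_q\lesssim D^2\nu^{1-1/r}$. Since $\|\sum|f_\theta|^2\|_q\le1$, this proves \eqref{eq:disp}.

To the groups with $\mu_G\le\mu^{2/c}$ we apply \eqref{eq:LP} and \eqref{eq:disp}. There are at most $\mu^{-2/c}$ other groups, and to them we apply Lemma \ref{lem:gain}, with $X\le D$, and \eqref{eq:disp}. The result is
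\[
D\lesssim\mu^{-1/2}+\mu^{-1}(1+\mu^2D)+\mu^{-c\vartheta/2}(1+\mu^cD)^\vartheta D^{1-\vartheta}.
\]
For a sufficiently small fixed $\mu$ this reads $D\le\frac12D+CD^{1-\vartheta}$. Hence $D\lesssim1$, which proves Theorem \ref{thm:dec}.

\begin{proof}[Proof of Corollary \ref{cor}]
The system is invariant under translation and dilation, so we may assume $\mathcal S\subset(0,1)$. Surround the points $t\in\mathcal S$ by separated intervals of a common length. Take $f_t(x)=e^{2\pi ix\cdot\ga_\circ(t)}\varphi(\rho x)$, with $\varphi$ as in \S\ref{sec:prelim}. For small $\rho$ we have $\|\sum f_t\|_{2s}^{2s}=J_{s,n}(\mathcal S)\|\varphi(\rho\,\cdot)\|_{2s}^{2s}$. Apply \eqref{eq:goal} if $2s<n(n+1)$, and Proposition \ref{prop:key} if $2s=n(n+1)$. For larger $s$, use the trivial bound $J_{s+1,n}(\mathcal S)\le|\mathcal S|^2J_{s,n}(\mathcal S)$.
\end{proof}

\section{Proof of Proposition \ref{prop:end}: the critical exponent}

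Take $p=p_*$, $f=1$, $B=B(0,R^n)$, and $\delta=1/R$. The left side of \eqref{eq:sq} tends to $\|E_{[0,1]}1\|_{L^p(\R^n)}$, which is infinite by \cite[Theorem 1.3]{ACK}. We show that the right side stays bounded.

Fix $x$ and put $P(t)=x\cdot\ga(t)$. Apart from $O(1)$ intervals $I$ near the real parts of the roots of $P'$ and $P''$, the function $|P'|$ is monotone on $I$ and varies by a bounded factor. On such intervals $|E_I1(x)|\lesssim\delta/(1+\|x\|_I)$. So, with $N_k(x)=\#\{I:\|x\|_I\le2^k\}$,
\[
\sum_I|E_I1|^2\lesssim\max_I|E_I1|^2+\delta^2\sum_{k\ge0}4^{-k}N_k .
\]

Drury \cite{Dru} proved that the extension operator for the moment curve in $\R^d$ maps $L^\infty$ to $L^p$ for $p>d(d+1)/2+1$. Rescaling $I$, and applying this with $d=n-1$ for each fixed $y_n$, gives
\[
\int|E_I1|^pw_B\lesssim\delta\int|E_{[0,1]}1(y)|^p(1+|y_n|)^{-E}dy\lesssim\delta .
\]
Summing over $I$ bounds the first term in $L^{p/2}(w_B)$.

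If $N_k(x)\ge\nu\ge1$, then $|P'|\le2^kR$ on one of $O(1/(\nu\delta))$ fixed intervals of length $\approx\nu\delta$, because the sublevel set has at most $n$ components. Hence
\[
|\{N_k\ge\nu\}|\lesssim(2^kR)^n(\nu\delta)^{-1-n(n-1)/2}=2^{kn}R^p\nu^{-1-n(n-1)/2}.
\]
For $n\ge3$ we have $p/2<1+n(n-1)/2$, so $\|\delta^2N_k\|_{p/2}\lesssim4^{kn/p}$. The sum over $k$ converges since $p>n$. This proves the proposition.

\end{document}
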